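\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Integrable geodesic flows with positive Liouville entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth Riemannian metrics on the two-sphere, arbitrarily close to the round one, whose geodesic flows are completely integrable and have positive entropy with respect to the Liouville measure. Liouville tori fill an open dense subset of the unit tangent bundle, and the Lyapunov exponents are nonzero on a nowhere dense set of positive measure.

The construction rests on inserting a dense family of elliptic islands into a hyperbolic toral automorphism without destroying its entropy.
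\end{abstract}

\maketitle

\section{Introduction}

We consider geodesic flows which are completely integrable by smooth first integrals, independent on an open dense set. We show that such a flow can have positive entropy with respect to the Liouville measure. This happens already on the two-sphere, for Riemannian metrics arbitrarily close to the round one in the $C^\infty$ topology (Theorem 2.1).

Bolsinov and Taimanov \cite{B-T1}, developing a construction of Butler \cite{Bu1}, found an integrable geodesic flow with positive topological entropy. Its hyperbolic orbits form a set of measure zero. They observed in \cite{B-T2} that the Liouville entropy must vanish when the integrals are independent almost everywhere. Under the other standard definition, with independence on an open dense set (see \cite{B-J}), this argument does not apply. Butler \cite{Bu2} then found smooth integrable volume preserving flows with positive metric entropy. Wojtkowski \cite{W2} generalized the geodesic flows of \cite{Bu1}, \cite{B-T1} to a class of reversible second order systems. In that class he obtained positive metric entropy together with an open set of invariant tori, and he conjectured that this set can be made dense. The examples with positive metric entropy in \cite{Bu2} and \cite{W2} are not geodesic flows of Riemannian metrics. To our knowledge no integrable Riemannian example was known, in any dimension.

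Our metrics and integrals are $C^\infty$. We do not know whether the metric can be real-analytic. The metric and the integrals cannot both be real-analytic, because then the topological entropy vanishes. This conjecture of Paternain was proved recently in \cite{C-J} and \cite{L-L-Z}.

Positive Liouville entropy on the sphere, without integrability, goes back to Donnay \cite{D}. Berger and Turaev \cite{Be-T} obtained positive metric entropy for area preserving maps close to the identity. The preprint \cite{P}, which is the closest to our work, obtains it for metrics near the round sphere by prescribing a local return map with the Nash--Moser theorem. Integrability requires two more things. All geodesics have to be controlled, although a change of the metric acts on every geodesic which crosses its support. And the chaotic set must have no interior.

The first requirement is met with the help of reversibility. A reversible contact form close to that of the round sphere defines a Riemannian geodesic flow, up to a diffeomorphism (Section 3). The method is in the line of Guillemin's construction of Zoll metrics \cite{G}. The linear estimate uses the identity of Guillemin and Kazhdan \cite{G-K} and an iteration like the Beurling transform of \cite{P-S-U}. It is dual to a uniqueness theorem of Flaminio \cite{F}.

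Next we show that any compactly supported area preserving map of the disc is a return map of a map close to the identity whose remaining dynamics is integrable (Sections 4 and 5). Approximation by shears was used for a related purpose by Turaev \cite{T}, and exact realization by return maps, without the area constraint, was obtained in \cite{B-G-H}.

The main part of the paper is the construction of an integrable map of the disc with positive entropy (Sections 6--9). We start from a toral automorphism with holes, as in \cite{K}, \cite{Be-T}. Orbits which come very close to a hole are delayed there for a long time, so that a $C^\infty$ small perturbation can have a large effect on them. We use this to make a periodic orbit through a given open set parabolic, and then replace it by an island similar to that of Przytycki \cite{Pr}. All other orbits keep a monotone quadratic form in the sense of \cite{W1}. Infinitely many such steps make the islands dense. The pieces are put together in Section 10.

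\section{Integrability and entropy}

We deal with area preserving diffeomorphisms of compact surfaces and with Reeb flows on closed three dimensional manifolds.

\begin{definition}\rm
A point is {\it regular} if some $C^\infty$ first integral has nonzero differential at this point. The system is {\it integrable} if the regular points are dense.
\end{definition}

The first integrals form a Fr\'echet space. Those with nonzero differential at a given regular point form an open dense subset of it. By the Baire theorem an integrable system has a single first integral $I$ with $dI\neq0$ on an open dense set. For the geodesic flow of a surface we extend $I$ to the tangent bundle by homogeneity and multiply it by a function of the energy which is flat at zero. This gives complete integrability in the sense of Liouville. By Sard's theorem the regular levels of $I$ fill an open dense set, and they consist of tori with quasi-periodic motions. So the flow is also integrable in the sense of \cite{W2}.

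Regular points are dense in any invariant open set on which the system is periodic. They are also dense for the time one map of an autonomous Hamiltonian flow on a surface.

By {\it entropy} we mean the metric entropy with respect to the area, or to the Liouville measure. By Pesin's formula it is the integral of the largest Lyapunov exponent. For a map $F$ this integral equals $\inf_m\frac1m\int\log\|DF^m\|$, so it is upper semicontinuous in the $C^1$ topology.

\begin{theorem}
Every $C^\infty$ neighborhood of the round metric on $\mathbb S^2$ contains a Riemannian metric whose geodesic flow is integrable and has positive Liouville entropy.
\end{theorem}

Such metrics have positive curvature. By the solution of the Weyl problem they are the metrics of smooth convex surfaces in $\mathbb R^3$.

Throughout the paper $|\cdot|_r$ is the $C^r$ norm.

\section{Reversible contact forms}

Let $Y$ be the unit tangent bundle of the round sphere $(\mathbb S^2,g_0)$. Let $\alpha_0$ be its contact form, and let $\iota$ reverse the tangent vectors. We identify the unit tangent bundles of conformal metrics by rescaling. The geodesic flow of $e^{2\rho}g_0$ is then the Reeb flow of $e^\rho\alpha_0$. A form $\alpha$ is {\it reversible} if $\iota^*\alpha=-\alpha$. Functions on $Y$ are called even or odd according to their parity under $\iota$.

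\begin{theorem}
Let $\mathcal U$ be a neighborhood of zero in $C^\infty(\mathbb S^2)$. If a reversible form $\alpha$ is sufficiently $C^\infty$ close to $\alpha_0$, then $\Psi^*\alpha=e^\rho\alpha_0$ for some $\rho\in\mathcal U$ and some diffeomorphism $\Psi$ of $Y$.
\end{theorem}

We first solve the linearized equation.

\begin{proposition}
Let $|\rho|_2$ be small and let $X$ be the Reeb field of $e^\rho\alpha_0$. Every smooth even function $h$ can be written as $h=\sigma+Xu$, where $\sigma\in C^\infty(\mathbb S^2)$, $u$ is odd, and
\[
|\sigma|_r+|u|_r\le C_r\left(|h|_{r+5}+|\rho|_{r+5}|h|_0\right).
\]
\end{proposition}

\begin{proof}
The curvature $K$ of $e^{2\rho}g_0$ is at least $\frac12$. Let $V$ generate the rotation of the fibers, and let $\Omega_k$ be the space of smooth functions with $Vf=ikf$. We write $f_k$ for the component of $f$ in $\Omega_k$, and $\|\cdot\|$ for the $L^2$ norm of the Liouville measure of $e^{2\rho}g_0$. By \cite{G-K} we have $X=\eta_++\eta_-$, where $\eta_\pm:\Omega_k\to\Omega_{k\pm1}$ are elliptic, $\eta_+^*=-\eta_-$, and $[\eta_+,\eta_-]=\frac i2KV$. Hence
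\begin{equation}\label{GK}
\|\eta_+f\|^2=\|\eta_-f\|^2-\tfrac k2\langle Kf,f\rangle,\qquad f\in\Omega_k.
\end{equation}
In particular $\eta_+\eta_-$ is invertible on $\Omega_k$ for $k\ge1$.

Let $v=\sum_{k\ge1}v_k$ be a finite sum, $w=\eta_-v$ and $f=Xw$. Pairing $f_k=\eta_+w_{k-1}+\eta_-w_{k+1}$ with $v_k$ and using \eqref{GK} we get
\[
\|w_{k-1}\|^2\le\|f_k\|\|v_k\|+\tfrac12\left(\|w_{k+1}\|^2+\|w_{k-1}\|^2-\tfrac k4\|v_k\|^2\right).
\]
So $\|w_{k-1}\|^2\le\|w_{k+1}\|^2+\frac4k\|f_k\|^2$, and summation gives
\begin{equation}\label{basic}
\sum_{k\ge1}k^{2m}\|w_{k-1}\|^2\le4\sum_{k\ge1}k^{2m}\|f_k\|^2,\qquad m\ge0.
\end{equation}

Assume first that $h$ has finitely many components. Solve the equations $\eta_+\eta_-v_k=h_k-\eta_-^2v_{k+2}$ for even $k\ge2$, going downward, and put $w=\eta_-v$. Then $(Xw)_k=h_k$ for all $k\ge1$. So $u=w+\bar w$ is odd and $h-Xu$ is a function on $\mathbb S^2$.

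Fix $s$ and put $B=(1+|\rho|_{s+2})^{1/s}$. By interpolation $|\rho|_{2+i}\le CB^i$ for $i\le s$, and the derivatives of $K$ of order $i$ have the same bound. Let $\|\cdot\|_r$ be the Sobolev norm, and put
\[
E_r=\sum_{i\le r}B^{r-i}\|h\|_i,\qquad
P_{j,m}^2=\sum_{l\ge j}(l+1)^{2m}\|\eta_-^jw_l\|^2 .
\]
We claim that $P_{j,m}\le CE_{j+m}$ for $j+m\le s$. For $j=0$ this is \eqref{basic}. For $j\ge1$ apply \eqref{basic} with $v$ replaced by $\sum_{l\ge j}\eta_-^{j-1}w_l$. Then
\[
f_k=\eta_-^jh_{k+j}+[\eta_+,\eta_-^j]w_{k+j-1}.
\]
By the Leibniz rule the commutator applied to $w_l$ has norm at most $C(l+1)\sum_{i<j}B^i\|\eta_-^{j-1-i}w_l\|$. Hence
\[
P_{j,m}\le CE_{j+m}+C\sum_{i<j}B^iP_{j-1-i,m+1},
\]
and the claim follows by induction on $j$.

Now we prove $\|w\|_r\le CE_r$ by induction on $r\le s$. We may neglect terms bounded by $C\sum_{i<r}B^{r-i}\|w\|_i$. Up to such terms it is enough to estimate the words of length $r$ in $\eta_\pm,V$ applied to $w$, and the letters of a word commute. By \eqref{GK} we have $\|\eta_+f\|\le\|\eta_-f\|+C\|f\|$ on $\Omega_k$ for $k\ge-s$. So every $\eta_+$ may be replaced by $\eta_-$, and we are left with $l^m\|\eta_-^jw_l\|$, $j+m=r$. The terms with $l\ge j$ are covered by the claim. For the finitely many $l<j$, identity \eqref{GK} also allows the opposite replacement. It gives $\eta_-^{j-1}\eta_+w_l=\eta_-^{j-1}h_{l+1}-\eta_-^jw_{l+2}$, which reduces the case $l$ to the case $l+2$.

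By interpolation we get $\|w\|_s\le C(\|h\|_s+|\rho|_{s+2}\|h\|_0)$. The construction is linear in $h$, so it extends to all smooth $h$. The Sobolev inequality with $s=r+3$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem 3.1]
The isotopy in the proof of Gray's stability theorem commutes with $\iota$. So we may assume that $\alpha=e^f\alpha_0$, with $f$ even and small.

Let $Z_U$ be the contact vector field with $\alpha_0(Z_U)=U$. It commutes with $\iota$ if $U$ is odd. Its Lie derivative multiplies $e^F\alpha_0$ by $A_F(U)=X_0U+Z_UF$, where $X_0$ is the Reeb field of $\alpha_0$. For a function $\rho$ on the sphere $A_\rho(U)=X(e^\rho U)$. We use the usual smoothing operators $S_t$, averaged over $\iota$, with
\[
|S_tf|_{r+j}\le Ct^j|f|_r,\qquad |f-S_tf|_r\le Ct^{-j}|f|_{r+j}.
\]
Functions on the sphere are smoothed on the sphere.

Start with $\rho_0=0$, $h_0=f$, and put $t_{n+1}=t_n^{5/4}$. At step $n$ we have the form $e^F\alpha_0$ with $F=\rho+h$; we omit the index. By Proposition 3.2 we solve $h+A_\rho(U)=\sigma$. Put $U'=S_tU$ and $\sigma'=S_t\sigma$, and let $\psi^\tau$ be the flow of $Z_{U'}$. The pullback by $\psi^1$ replaces $F$ by
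\[
F_{n+1}=F\circ\psi^1+\int_0^1(X_0U')\circ\psi^\tau d\tau
=F+\int_0^1A_F(U')\circ\psi^\tau d\tau .
\]
We put $\rho_{n+1}=\rho+\sigma'$, so that
\[
h_{n+1}=A_\rho(U'-U)-(\sigma'-\sigma)+Z_{U'}h
+\int_0^1\left(A_F(U')\circ\psi^\tau-A_F(U')\right)d\tau .
\]
Let $\epsilon_n=|h_n|_5$ and $N_{n,r}=1+|\rho_n|_r+|h_n|_r$. Suppose that $|\rho_n|_7$, $|h_n|_7$ and $t_n^6\epsilon_n$ are small. We have
\[
|U'|_r+|\sigma'|_r\le C_rt_n^r\epsilon_n,\qquad |U|_{r-5}+|\sigma|_{r-5}\le C_rN_{n,r}.
\]
The first formula for $F_{n+1}$, and the formula for $h_{n+1}$ together with $|h|_6\le C\epsilon_n^{1/2}$, give for $r\ge11$
\[
N_{n+1,r}\le C_rt_n^6N_{n,r},\qquad
\epsilon_{n+1}\le C_rt_n^{11-r}N_{n,r}+Ct_n^{13}\epsilon_n^{3/2}.
\]
Given $k\ge7$, fix $\mu=k+60$ and $r=2\mu+40$. Take $t_0$ large and then $f$ small. By induction $N_{n,r}\le2t_n^{25}$ and $\epsilon_n\le t_n^{-\mu}$. The smallness assumptions persist, since $|h_n|_7\le C(\epsilon_nN_{n,9})^{1/2}$ and $|\rho_n|_k\le C\sum_j t_j^{k-\mu}$.

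The first recursive inequality gives $N_{n,r}=O(t_n^{25})$ for every $r$. The second then improves $\epsilon_n=O(t_n^{-\mu})$ to $\epsilon_n=O(t_n^{-\mu-1})$ for every $\mu\ge60$. So $\epsilon_n$ decays faster than any power of $t_n$, and the norms $|U'|_r+|\sigma'|_r$ are summable for every $r$. The functions $\rho_n$ and the compositions of the maps $\psi^1$ converge in $C^\infty$ to the required $\rho$ and $\Psi$, and $|\rho|_k$ is as small as we wish.
\end{proof}

\section{Plugs}

The Hamiltonian $y$ generates the translation $\dot u=1$ in the $(u,y)$ plane. A {\it plug} is a Hamiltonian $H$ which equals $y$ outside a box. If the level $H=h$ crosses the box, the plug changes its passage time by a {\it delay} $T(h)$. The delays of several plugs add up. We need two kinds of plugs.

\smallskip
\noindent{\it Simple plugs.} Let $0\le b\le1$ be a function with integral $1$ supported in $(1,3)$. Let $\Delta\ge-\frac12$ be a function with integral zero supported in $(-3,3)$, and let $W$ be its compactly supported primitive. Define $H$ by
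\[
y=H+b(u)W(H).
\]
Then $\dot u=(1+b\Delta)^{-1}$, so the delay equals $\Delta$. The norms of $H-y$ are bounded polynomially by those of $\Delta$, and they are small if the latter are small.

\smallskip
\noindent{\it Slow plugs.} Now let $0\le b\le1$ be supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. Choose a function $Z$ with $Z'\le1$, such that $Z(z)=z$ for $|z|\le\frac14$, $Z''<0$ on $(\frac14,\frac12)$, and $Z$ equals one constant $c$ for $z\ge\frac12$ and for $z\le-1$. For $0\le\theta<1$ put
\[
H_\theta=z-(1-\theta)b(u)Z(z),\qquad z=y+(1-\theta)c\,b(u).
\]
The coordinates $(u,z)$ are symplectic, and $\dot u=\partial_zH_\theta\ge\theta$. The delay $T_\theta$ vanishes for $|h|\ge2$. All levels $h>0$ cross the box, even for $\theta=0$. Since $H_\theta$ is convex in $z$ for $z\ge0$, the delay is nonincreasing for $h>0$. For $\theta>0$ it is constant on $|h|\le\theta/4$, because these levels stay where $H_\theta$ is linear in $z$.

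In the {\it core} $\{|u|\le\frac12,\ |z|\le\frac14\}$ we have $H_\theta=\theta z$. So other plugs can be placed in the core. {\it Nesting} a plug $H$ with delay $T$ means replacing $\theta z$ by $\frac{\theta}{100}H(100u,100z)$. It adds the delay
\begin{equation}\label{nest}
\frac1{100\theta}\,T\!\left(\frac{100h}{\theta}\right).
\end{equation}

\section{Maps close to the identity}

\begin{theorem}
Suppose that a compactly supported area preserving diffeomorphism $g$ of the open disc is integrable and has positive entropy. Then there are diffeomorphisms with all these properties arbitrarily $C^\infty$ close to the identity.
\end{theorem}

We embed the disc in the part $|\eta|<1$ of the cylinder $\mathbb R/\mathbb Z\times\mathbb R$ with coordinates $(t,\eta)$, multiplying the area by a constant. The group of compactly supported area preserving diffeomorphisms of the disc is connected, so $g$ is generated by a compactly supported time dependent Hamiltonian.

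A {\it twist} with data $(\varphi,\psi)$ is the map $(t,\eta)\mapsto(t+\psi(\eta),\eta)$ conjugated by $(t,\eta)\mapsto(t,\eta+\varphi(t))$. It is the time one map of the Hamiltonian $\Psi(\eta-\varphi(t))$, where $\Psi'=\psi$.

\begin{lemma}
Fix $M$. For large $N$ there is a product $w$ of at most $N^3$ twists, with zero total flux, such that $g\circ w^{-1}=id+O(N^{-M})$ in every $C^r$. The data satisfy $|\varphi|_0\le1$, $|\varphi|_r\le C_rN^r$, $|\psi|_r\le C_r$ and $\operatorname{supp}\psi\subset(-2,2)$.
\end{lemma}

\begin{proof}
All estimates hold in every $C^r$. Write $g$ as a product of $N$ Hamiltonian maps of the form $id+O(N^{-1})$. It is enough to approximate each of them up to $O(N^{-M-1})$ by $O(N)$ twists.

Let $f=id+O(N^{-a})$, $a\ge1$, be compactly supported with zero flux. A generating function gives $f=id+X_K+O(N^{-2a})$, where $X_K$ is the field of a compactly supported Hamiltonian $K=O(N^{-a})$. Expand $K$ in a Fourier series in $t$ and discard the frequencies $m>N$. The constant term generates a twist. Any other term is $c(\eta)e(t)$, where $e$ is a sine or a cosine and $c=O(N^{-a}m^{-j})$ for every $j$. Put $\sigma=N^{-1/4}$ and $\Psi'=-c/\sigma$. Then
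\[
\Psi(\eta-\sigma e(t))-\Psi(\eta)=c(\eta)e(t)+O(\sigma N^{-a}m^{-2}).
\]
The two Hamiltonians on the left generate twists with opposite fluxes. The norms of all these Hamiltonian fields have sum $O(N^{-a}/\sigma)$. So the product $w'$ of all the twists is
\[
id+X_K+O(\sigma N^{-a}+N^{-2a}\sigma^{-2}),
\]
and $f\circ w'^{-1}=id+O(N^{-a-1/4})$. The support has grown by at most $\sigma$. We repeat this $4M$ times.
\end{proof}

\begin{proof}[Proof of Theorem 5.1]
Fix $k\ge1$. The exponents $C$ below depend only on $k$. Put $n=N^3$, and let $(\varphi_j,\psi_j)$, $1\le j\le n$, be the data of Lemma 5.2, some of them trivial. We will choose $M$ at the end.

Take the slow plug with $\theta=100^{-k-1}$. Divide the set $\theta/10<|h|<3$ into a fixed number of intervals on which $T_\theta$ oscillates by less than $\frac1{20}$. In each of them give every $j$ its own subinterval, with lengths and gaps of order $1/n$. Let $\Sigma_j$ be the union of the subintervals of $j$. Approximate $T_\theta$ from below by a step function with values in $\frac1{10}\mathbb Z$ and support in $(-3,3)$, whose jumps are smoothed in $\Sigma_j$. Add a positive bump in $\Sigma_j$ to restore the integral. The resulting function $T_j$ differs from $T_\theta$ by the delay of a simple plug with $C^{k+1}$ norm at most $n^C$. Placing the two plugs one after the other we get a plug with delay $T_j$.

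Nest this plug in itself repeatedly, so that there are $m$ levels $i=0,\dots,m-1$. Put $\delta=(\theta/100)^m$ and $s=\delta/n^3$. Let $1/v$ be a large integer divisible by $10$. Choose $\tilde\psi_j$ supported in $(10j,10j+1)$ with $\int(\psi_j+\tilde\psi_j)=0$. In the last core nest a simple plug which adds the delay $-v(\psi_j+\tilde\psi_j)(h/s)$.

Call the resulting Hamiltonian $H_j$. Level $i$ contributes to its $C^{k+1}$ norm at most $(100^k\theta)^in^C$. Hence $|H_j-y|_{k+1}\le n^C$, uniformly in $m$. By \eqref{nest} its delay is
\[
\sum_{i<m}100^{ki}\,T_j\!\left((100/\theta)^ih\right)-v(\psi_j+\tilde\psi_j)(h/s).
\]

Let $\tau(u,y)=(u+v,y)$, and let $P_j$ be the time $v$ map of $H_j$. The map $K_j(u,y)=(u,y+s\varphi_j(u/v))$ commutes with $\tau$. So $K_jP_jK_j^{-1}$ equals $\tau$ outside a box. If $\delta\le(v/N)^{k+2}$, then $K_j$ is bounded in $C^{k+1}$, and $K_jP_jK_j^{-1}$ is $vn^C$ close to $\tau$ in $C^k$.

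The orbits of $\tau$ form a cylinder with coordinates $t=u/v$ and $\eta=y/s$. Passage through the box acts on it as a twist with data $\varphi_j$ and the delay multiplied by $-1/v$. For $|\eta|\le4$ this is the twist $(\varphi_j,\psi_j)$, because the other terms contribute integers. For the same reason it is the identity elsewhere, except on finitely many annuli. These come from $\tilde\psi_j$ and from the rescaled sets $\Sigma_j$. The annuli belonging to different $j$ are disjoint, since in the variable $\eta$ the gaps between them exceed $2$ and $|\varphi_j|\le1$.

Place these $n$ boxes one after the other on an annulus $u\in\mathbb R/10(n+1)\mathbb Z$, and use the last section for the remainder $r=g\circ w^{-1}$. In the variables $(u,y)$ the map $r$ commutes with $\tau$ and is $O(s^{-C}N^{-M})$ close to the identity in $C^{k+1}$. It has zero flux. Cutting off its generating function in $u$ we get a map $\tilde r$, equal to the identity at the left end of the section and to $r$ at the right end. Passage through $\tilde r\tau\tilde r^{-1}$ acts on the cylinder as $r$. Finally, for $|y|\ge4$ replace $\tau$ by $(u+v\chi(y),y)$, where $\chi$ is a cutoff function.

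We have obtained a compactly supported map $f$ of the annulus. Its return map to a fundamental domain of $\tau$ equals $g$ for $|\eta|\le4$. Elsewhere it consists of twists on disjoint annuli and of the identity. First integrals of the return map lift to first integrals of $f$, and in the cutoff zone $y$ is an integral. So $f$ is integrable, and by Abramov's formula it has positive entropy.

Rescale $u$ to the unit circle, which costs a factor $n^C$, and embed the annulus in the disc. Take $v$ to be a sufficiently high power of $1/N$. Then take $m$ such that $\delta$ is comparable to a sufficiently high power of $v$, and then take $M$ large. These powers do not depend on $M$. Hence $|f-id|_k\to0$ as $N\to\infty$.
\end{proof}

\section{A toral automorphism with delays}

Let $\lambda=4+\sqrt{15}$, $L=\log\lambda\approx2.06$, and $A(x,y)=(\lambda x,y/\lambda)$. The map $A$ preserves the lattice
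\[
\Gamma=\{(a+b\sqrt{15},\,a-b\sqrt{15})\ |\ a,b\in\mathbb Z\}.
\]
For a nonzero vector $v=(x_0,y_0)\in\Gamma$ put $\nu=x_0y_0=a^2-15b^2$. We have $\nu=1$ exactly for $v=\pm A^j(1,1)$, and otherwise $|\nu|\ge4$. Indeed, the value $-1$ is excluded modulo $3$, and $\pm2,\pm3$ are excluded modulo $5$.

Remove from $\mathbb R^2/\Gamma$ the four points of order at most two, and divide by $\pm1$. Near each puncture use the coordinates $x+iy=\sqrt{2\varrho}\,e^{i\vartheta}$ and attach a disc $-1\le\varrho\le0$, a {\it hole}. We get a sphere with the area form $d\varrho\wedge d\vartheta$ in the holes. Near the punctures $A$ is the time $L$ map of $H=xy=\varrho\sin2\vartheta$, followed by a permutation of the punctures. We extend $H$ into the holes by the same formula and cut it off for $\varrho\le-\frac12$. This extends $A$ to an area preserving diffeomorphism of the sphere. It is the identity near the center of the hole at the origin, so it is a compactly supported map of a disc.

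Fix a small $r$, not a power of $\lambda$. Then fix $h_0\ll r^2$ and put $h_1=e^{-3L}h_0$. Take a small flow box of $H$ around a point of the arc $\varrho=0$, $0<\vartheta<\pi/2$, of the hole at the origin, so small that $|H|<h_1$ in it. We will change $H$ by plugs in this box. The map $F_0$ is obtained by inserting a rescaled slow plug with $\theta=0$.

A {\it pass} is a maximal piece of an orbit in the region $|x|,|y|\le r$, $0<H<h_0$, outside the hole. Within the box we count the side $H>0$ as the outside of the hole. A pass has a level $h=H$. It has an entrance coordinate $s=-\log|y|$ and an exit coordinate $t=\log|x|$, taken modulo $L$ at its first and last point. The exits form a cylinder $\mathcal C$ with the area form $dt\wedge dh$. If $T$ is the total delay, then
\[
t-s=\tau(h):=\log h-T(h).
\]
We call $d=\tau'$ the {\it slope}. Slow plugs only increase it, so $d\ge1/h$ for $F_0$. A pass is {\it deep} if $h<h_1$. The other passes have no delay.

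Between two passes the orbit follows $A$. Let $(x,y)$ be the exit point. There is a lattice vector $v=(x_0,y_0)$ such that the next level is $h'=(x-x_0)(y-y_0)$. We have $x=x_0(1+a)$ and $y=-y_0b$ with $a,b=O(h_0/r^2)$, and
\[
h=-\nu(1+a)b,\qquad h'=-\nu(1+b)a .
\]
So $a$ and $b$ are analytic functions of $h/\nu$ and $h'/\nu$. We call this transition a {\it bond}. It is area preserving, and it is given by
\begin{equation}\label{bond}
t=\partial_1S,\quad s'=-\partial_2S,\qquad
S=h\log|x_0|+h'\log|y_0|-\frac{hh'}\nu+\dots
\end{equation}
The omitted terms have order at least three and are divisible by $hh'$. For small $h_0$ their second derivatives are less than $10^{-3}$, for all $v$. A bond is {\it strong} if $\nu=1$. We will also use the vectors $(2,2)$ and $(3+\sqrt{15},3-\sqrt{15})$, with $\nu=4$ and $\nu=-6$. For these three vectors and small $r$, every pair $(h,h')$ is realized by two consecutive passes.

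We also allow finitely many {\it corrections}. A correction is a very small area preserving perturbation supported near one exit or entrance point of a deep pass. We count it as a part of the adjacent bond, whose function $S$ is then slightly changed.

The reflection $(x,y)\mapsto(y,x)$ preserves $\Gamma$ and conjugates $A$ to $A^{-1}$. It reverses the sequences of passes and exchanges $t$ with $-s$. We will make the corrections in mirror pairs, so that this symmetry is kept.

For consecutive passes $a,\dots,b$ of an orbit and two {\it weights} $\alpha,\beta$ consider the quadratic form
\[
Q(u)=\alpha u_a^2+\sum_{a<i<b}d(h_i)u_i^2+\beta u_b^2-\sum_{a\le i<b}S_i''(u_i,u_{i+1}).
\]
Here $S_i''$ is the Hessian form of the $i$-th bond; from now on $h_i$ with a running index is the level of the $i$-th pass. For a tangent vector carried along the orbit put $u_i=\delta h_i$. At a pass with a backward weight $\beta$ and a forward weight $\alpha$ define
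\[
q^-=u(\delta s+\beta u),\qquad q^+=u(\delta t-\alpha u).
\]
From $\delta t-\delta s=du$ and \eqref{bond} we get
\begin{equation}\label{mono}
q^+-q^-=(d-\alpha-\beta)u^2,\qquad q_b^--q_a^+=Q(u).
\end{equation}

\section{An island}

A function $\mathcal S(\xi,\xi')$ with $\partial_1\partial_2\mathcal S<0$ generates an area preserving map by $p=-\partial_1\mathcal S$, $p'=\partial_2\mathcal S$. We identify a step of an orbit with the pair $z=(\xi,\xi')$.

\begin{lemma}
On a closed square centered at $0$ let
\[
\mathcal S=(\xi-\xi')^2a(\xi,\xi')+\kappa(\xi^4+\xi'^4),\qquad a,\kappa>0,
\]
and suppose that $\mathcal S''\ge c|z|^2\,Id$ with $c>0$. There is a function $\tilde{\mathcal S}$, arbitrarily $C^\infty$ close to $\mathcal S$ and equal to it outside an arbitrarily small neighborhood $B$ of $0$, whose map has the following properties.
\begin{itemize}
\item[(i)] It has an invariant open disc around $0$ in $B$, the {\rm island}, in which it is the time one map of a Hamiltonian flow.
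\item[(ii)] An orbit which stays in the square for all times lies in the closed island.
\item[(iii)] An orbit outside the closed island splits into single steps and finite segments contained in $B$, on each of which the sum of the Hessians $\tilde{\mathcal S}''$ is positive definite.
\end{itemize}
\end{lemma}

\begin{proof}
The map has a fixed point with unipotent linear part. So its Taylor series is the time one map of a formal Hamiltonian $K$. Give $\xi$ the weight $1$ and $p$ the weight $2$, and put $a_0=a(0,0)$. Then
\[
K=\frac{p^2}{4a_0}-2\kappa\xi^4+\text{terms of weight at least }5 .
\]
Realize this series by a smooth function $K$. The generating function of its time one map differs from $\mathcal S$ by a flat function. Interpolating between the two in a small ball we get a function $\mathcal S_1$, arbitrarily close to $\mathcal S$, with $\mathcal S_1''\ge\frac c2|z|^2\,Id$. Near $0$ it generates the time one map of $K$.

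Let $p_0(\xi)$ solve $\partial_pK=0$. Then $K(\xi,p_0(\xi))=-v(\xi)^4$, where $v$ is smooth, $v(0)=0$ and $v'(0)^4=2\kappa$. Put $K_\epsilon=K+2\epsilon v^2\chi$, where the cutoff $\chi$ equals $1$ near $0$ and is supported where the map is the flow of $K$. Let $\tilde{\mathcal S}$ generate the map modified by using $K_\epsilon$. Near $0$ we have
\[
K_\epsilon(\xi,p_0(\xi))=\epsilon^2-(v^2-\epsilon)^2 .
\]
So there are two saddles at $v=\pm\sqrt\epsilon$ on the same level $\epsilon^2$. Their separatrices bound the island.

Consider an orbit of $\mathcal S_1$ which stays in the square for all times. By convexity $\mathcal S_1\le\xi\partial_1\mathcal S_1+\xi'\partial_2\mathcal S_1$, and along an orbit the right side telescopes. Hence $\sum\mathcal S_1<\infty$, so the orbit tends to $0$ in both directions. Then the same inequality gives $\sum\mathcal S_1=0$, and the orbit is the fixed point. By compactness, for small $\epsilon$ the orbits in (ii) stay near $0$. There they are bounded orbits of $K_\epsilon$, and (ii) follows.

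We have $\tilde{\mathcal S}''=\mathcal S_1''+O(\epsilon)$. So the Hessian can fail to be positive definite only at steps with $|z|^2\le C\epsilon$. Consider such a step outside the closed island.

If $K_\epsilon\le\epsilon^2$, then $v^2\ge\epsilon$ and $\xi'-\xi=O(\xi^2)$. To first order the perturbation of the generating function is $-2\epsilon$ times the integral of $v^2$ along the step. Therefore
\[
\tilde{\mathcal S}''(u,u')=(2a_0+O(\xi))(u-u')^2+(12v^2-4\epsilon)v'(0)^2u^2
+O(\xi^2)u(u-u')+O(\xi^3)u^2 .
\]
This form is positive definite, since $12v^2-4\epsilon\ge8v^2$.

If $K_\epsilon>\epsilon^2$, the orbit crosses a fixed small interval $|\xi|\le r_1$, with $\dot\xi=\partial_pK_\epsilon\ne0$. Take this crossing as the segment, and let $(\dot\xi_i,\dot p_i)$ be the Hamiltonian field at its points. This field is invariant under the map. Hence for any numbers $\zeta_i$ and $u_i=\dot\xi_i\zeta_i$ we have
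\[
\sum\tilde{\mathcal S}''(u_i,u_{i+1})=
-\sum\partial_1\partial_2\tilde{\mathcal S}\cdot\dot\xi_i\dot\xi_{i+1}(\zeta_i-\zeta_{i+1})^2
+\Big[\dot\xi\dot p\,\zeta^2\Big]_{\text{start}}^{\text{end}} .
\]
At the ends $\dot p=8\kappa\xi^3+O(\xi^4)$ for small $\epsilon$. So $\dot\xi\dot p$ is negative at the start and positive at the end, and the form is positive definite.
\end{proof}

\section{Windows and blocks}

We construct maps $F_1,F_2,\dots$, adding at each step one periodic orbit, its mirror image, and islands around them. We first list the properties of $F_n$.

For every {\it generation} $j\le n$ there are three closed intervals $I_j^-$, $I_j^+$, $I_j^0$, the {\it windows}. They are centered at $2\Phi_j$, $3\Phi_j$, $4\Phi_j$ and are shorter than $\Phi_j/1000$. Here $\Phi_1\le h_1/1000$ and $\Phi_{j+1}\le\Phi_j/1000$. We require the following.

\begin{itemize}
\item[(W1)] In the windows $1.3\le d\le200$. Outside them $d\ge100$. For $h\le\Phi_n$ we have $d\ge1/h$, and the innermost slow plug has $\theta=0$ and acts only on $|h|<\Phi_n/2$.
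\item[(W2)] Modulo $L$, the function $\tau$ is at distance at least $0.1$ from $0$ on $I_j^\pm$, and at distance at most $\Phi_j/10$ from $-5\Phi_j$ on $I_j^0$.
\end{itemize}

A pass is {\it weak} if its level lies in a window, and {\it firm} otherwise. It is {\it critical} if it and both its neighbors are weak and both its bonds are strong. Let $h_-$ and $h_+$ be the levels of the neighbors of a critical pass. By \eqref{bond}, $\tau(h)=-(h_-+h_+)(1+O(h_0))$ modulo $L$. So by (W2) a critical pass lies in some $I_j^0$, and its neighbors lie in $I_j^-$ and $I_j^+$, in one of the two orders.

Generation $j$ has a periodic orbit, the {\it cycle}. It has consecutive passes at the levels $2\Phi_j$, $4\Phi_j$, $3\Phi_j$, joined by strong bonds. We call these passes {\it marked}. From the last of them the cycle returns to the first by a long segment, whose intermediate passes have $h>1000\Phi_j$. The mirror cycle has the same levels in the opposite order.

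\begin{itemize}
\item[(W3)] Suppose that an orbit follows the cycle, or its mirror image, from one marked pass to the next, and that both passes lie in the corresponding windows. Then it follows the cycle to one more marked pass in each direction. The new levels differ from those of the cycle by less than $\Phi_j/10$.
\end{itemize}

Thus a critical pass extends to a maximal segment which follows a cycle, with all interior marked passes in their windows and with firm ends. We call this segment a {\it block}. It may be infinite. All passes of a block of generation $j$ have $h\ge\Phi_j$. So two different blocks either have at most an end in common, or one lies within a long segment of the other. A pass is {\it free} if it is not interior to any block.

\begin{itemize}
\item[(W4)] An orbit which is a block infinite in both directions lies in a closed island. On a finite block the form $Q$ with the weights $21$ is positive definite. It is at least $c_ju^2$, where $u$ is the variable of the last marked pass but one, and $c_j>0$. On a block with one end, $Q$ is positive on nonzero sequences of finite support.
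\end{itemize}

We assign weights to the two ends of a bond as follows. A firm pass always has the weight $21$. A weak pass has the weight $0.06$ if the other end is firm, and $1/|\nu|+0.01$ if the other end is weak. The form $Q$ of a single bond is then uniformly positive definite. The two weights of a weak pass which is not critical add up to at most $1.01+0.26$. So at every free pass
\begin{equation}\label{spare}
d-\alpha-\beta\ge0.02 .
\end{equation}

\begin{proposition}
Assume {\rm (W1)--(W4)}. Let a tangent vector have $q^+>0$ at a free pass. Then $u\ne0$ at all later passes. The quantities $q^\pm$ increase along the later free passes, and at each of them $|\delta s|\le C|u|$ and $q^+\ge(1+c)q^-$. The constants $C,c>0$ depend only on the map.
\end{proposition}

\begin{proof}
Two consecutive free passes are joined by a bond or by a block. In both cases $Q$ is positive definite, so $q^\pm$ increase by \eqref{mono} and \eqref{spare}. Suppose that $u_b=0$ at a later pass, free or not, and let $a$ be the last free pass before it. Then $q_b^-=0$, so $Q(u)<0$ on $[a,b]$. Extending $u$ by zero we contradict the positivity on the bond or block which starts at $a$.

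At a free pass let $u'$ be the variable of the previous pass, or of the previous marked pass if a block ends there. Then $|\delta s|\le C(|u'|+|u|)$. For a long segment this uses its generating function, which is described in the next proof. Hence
\[
cu'^2\le q^-\le C(|u'|+|u|)|u| .
\]
So $|u'|$ and $|\delta s|$ are at most $C|u|$, and $q^-\le Cu^2$. Now apply \eqref{spare}.
\end{proof}

An {\it excursion} is an orbit segment which starts at an exit with $h=0$, ends at an entrance with $h'=0$, and has at least one pass in between. It is {\it good} if its first bond is $(2,2)$, its last bond is $(2,2)$ or $(3+\sqrt{15},3-\sqrt{15})$, and $\partial h'/\partial t>0$.

\begin{proposition}
Let $F_{n-1}$ satisfy {\rm (W1)--(W4)} and have a good excursion. Then there is a map $F_n$ satisfying {\rm (W1)--(W4)}, arbitrarily $C^\infty$ close to $F_{n-1}$, whose new cycle follows this excursion arbitrarily closely. The old islands and blocks are unchanged, and $\Phi_n$ can be taken arbitrarily small.
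\end{proposition}

\begin{proof}
{\it The excursion.} Assign weights as if its two ends were weak passes. Both end weights are at most $0.26$, and every block which meets the excursion lies within it. So $Q$ with the end weights $0.26$ is positive definite, and the same holds for nearby segments. The transition from $(t,h)$ to $(s',h')$ has a generating function $S^*(h,h')$ as in \eqref{bond}. Minimizing $Q$ over the interior variables replaces all the bonds by $S^*$. Write the Hessian of $S^*$ at $0$ as $m_+u^2+2euu'+m_-u'^2$. Positivity gives an upper bound for this form, and setting the interior variables to zero gives a lower bound. Since the excursion is good, we obtain
\[
-0.001\le m_\pm\le0.26,\qquad 0<e<0.27 .
\]

{\it The slope.} Replace $\theta=0$ in the innermost slow plug by a small $\theta>0$. Below $o(1)$ refers to $\theta\to0$. The excursion persists, and $S^*$ changes by $o(1)$. The delay of this plug is constant for $|h|\le5\Phi$, where $\Phi=\Phi_n$ is a fixed multiple of $\theta$. In its core we nest a new slow plug with $\theta=0$. By \eqref{nest} it acts only on $|h|<\Phi/2$.

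Next to it in the core we place a simple plug. With it we can prescribe $d$ on $[\Phi,5\Phi]$, equal to $1/h$ near the ends, provided that $\Phi d$ stays bounded in $C^\infty$ as a function of $h/\Phi$. Indeed, the required delay $\Delta$ is then bounded in $C^\infty$ in the variable $h/\Phi$. We keep it constant on $[0,\Phi]$ and cancel its integral on $h<0$. The speed in the core is $O(\theta)$, so the function $W$ of the simple plug is $O(\theta)$. Thus the total change of the Hamiltonian tends to zero in $C^\infty$. It does not affect the levels visited by the old blocks.

Fix a small $w\le10^{-4}$, depending on the excursion but not on $\theta$. Let $I^0$ have the half-length $w\Phi$, and let $I^\pm$ have the half-length $2w\Phi$. On the middle half of $I^\pm$ put $d=\frac32+m_\pm$. On the rest of $I^\pm$ let $d$ increase from this value towards the ends, where it lies between $100$ and $200$. By adding positive bumps to $d$ outside the windows we can prescribe $\tau$ modulo $L$ at the three centers. We choose these values so that the levels $2\Phi,4\Phi,3\Phi$, two strong bonds and $S^*$ form a periodic orbit. Then $\tau(4\Phi)=-5\Phi+O(\Phi^2)$. The values $\tau(3\Phi)$ and $\tau(2\Phi)$ are within $O(h_0)$ of $\log2$ or of $\log(\sqrt{15}-3)\approx-0.136$.

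Once $d\le200$ is arranged on $I^0$ as well, (W2) follows. So does (W3) for small $w$. Indeed, if two consecutive marked passes lie in their windows, their coordinates $s,t$ differ from those of the cycle by $O(w\Phi)$. The next and the previous levels then differ from those of the cycle by $O(w\Phi/e)$.

{\it One turn of the cycle.} Let $\Sigma(h,h')$ generate the transition from the exit at $4\Phi$ to the next entrance at $4\Phi$. We compute it with $\tau$ extended affinely from the middle halves of $I^\pm$. Its derivatives are bounded uniformly in $\theta$. Put $c=2/(\frac32-e)$, so that $\frac43<c<2$. Consider the form
\[
Q_0=\tfrac c2(u^2+u'^2)+2uu_++2u_-u'+\tfrac32(u_+^2+u_-^2)-2eu_+u_- .
\]
It is the limit of $Q$ on one turn, with the weights $c/2$, after the interior of the long segment has been eliminated. Testing $u'=\pm u$ we find
\[
\min_{u_\pm}Q_0=A_0(u-u')^2,\qquad
4A_0=\frac2{\frac32-e}-\frac2{\frac32+e}>0 .
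\]
Hence $Q_0\ge0$ and
\[
\Sigma''=\tfrac c2(u^2+u'^2)-A_0(u-u')^2+o(1).
\]
Suppose that both ends of a turn lie in $I^0$ and the two other marked passes lie in $I^\pm$. The deviations of these two levels from the centers solve a linear system with diagonal entries at least $\frac32-o(1)$ and off-diagonal entries $e+o(1)$ in absolute value. So they are less than $w\Phi$, and $\Sigma$ describes the true transition.

Put $\xi=h-4\Phi$. On $I^0$ define $\tau=\Theta'$, where
\[
\Theta(h)=\Sigma(h,h)+10\,\xi^4/(w\Phi)^2 .
\]
This agrees with the value of $\tau(4\Phi)$ chosen above. It gives $d=c+o(1)+120\,\xi^2/(w\Phi)^2$, so (W1) can be satisfied. The return map to $I^0$ is generated by
\[
\mathcal S=\tfrac12\Theta(h)+\tfrac12\Theta(h')-\Sigma(h,h')+\omega(h)-\omega(h'),
\]
where we choose $\omega'(h)=\frac12(\partial_1\Sigma-\partial_2\Sigma)(h,h)$. With this choice
\[
\mathcal S=(\xi-\xi')^2a+\kappa(\xi^4+\xi'^4),\qquad\kappa=5/(w\Phi)^2 .
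\]
Here $a=A_0/2+o(1)$ has bounded derivatives, and $\omega''=o(1)$. The Hessian of the first term is at least $\frac12A_0(u-u')^2-C|z|^2(u^2+u'^2)$. The second term contributes $12\kappa(\xi^2u^2+\xi'^2u'^2)$, and $\kappa\to\infty$. So for small $\theta$ the function $\mathcal S$ satisfies the assumptions of Lemma 7.1 on $I^0\times I^0$.

We fix such a $\theta$. We replace $\mathcal S$ by $\tilde{\mathcal S}$ by means of a correction at the exit of the pass at $4\Phi$, and we make the mirror correction. The islands given by Lemma 7.1 are the islands of generation $n$.

{\it Verification of {\rm (W4)}.} By symmetry we consider only the blocks which follow the cycle itself. The first statement is Lemma 7.1(ii). Cut a block at its interior passes in $I^0$, and split the slope there into the weights $d/2\pm\omega''$. On a complete turn the form $Q$ is positive definite in the interior variables, and its minimum over them is $\tilde{\mathcal S}''$. By Lemma 7.1(iii) the complete turns have a positive definite sum.

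There remains one piece at each end of the block. After the interior of the long segment is eliminated, its form is bounded below, up to $o(1)$, by $Q_0$ with the missing variables set to zero, plus $19u^2$ at the firm end. The kernel of $Q_0$ is spanned by a vector with no zero entries. So this form is positive definite, which proves (W4).
\end{proof}

\section{Coexistence of integrability and positive entropy}

\begin{lemma}
Let $F_n$ satisfy {\rm (W1)--(W4)}. Every nonempty open set $O\subset\mathcal C$ which meets no island is crossed by a good excursion.
\end{lemma}

\begin{proof}
By (W4) and Poincar\'e recurrence, almost every point of $O$ has a free pass in its future. For almost every point the nearby bonds, weights and blocks are locally constant. Passing to an image of a small ball, we may assume that $O$ consists of free passes with constant weights.

Let $W^s$ be the set of points whose orbits reach an entrance with $h=0$. Define $W^u$ symmetrically. We first show that $W^s$ meets $O$.

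Foliate $O$ by segments with $q^+>0$. Almost every point returns to $O$ with positive frequency. By Proposition 8.1, at its free passes $|u|$ grows exponentially in time. Almost every point also makes infinitely many deep passes, because $A$ is ergodic. Infinitely many of them are free, since the ends of blocks are deep. Choose a segment $\gamma$ on which almost every point has these properties, and suppose that $\gamma$ misses $W^s$.

If a pass is defined along an arc of $\gamma$, its exit coordinate $t$ varies there by at most $L$. Otherwise the arc would cross the line $t=0$, which leads to $W^s$ by the strong bond.

We claim that every deep pass of a point of $\gamma$ continues to a pass of all points of $\gamma$. Suppose that some pass is defined on all of $\gamma$, and lift its exits to a curve in the quadrant $x,y>0$. Let $(x_0,y_0)$ be the first lattice point at which some point of this curve makes a deep pass. Until then all points follow $A$. The function $h'=(x-x_0)(y-y_0)$ does not vanish on the curve, because $\gamma$ misses $W^s$. Suppose that it reaches $h_0$. Then on some arc it runs from $h_1$ to $h_0$. By \eqref{bond} $s'$ is nearly constant on that arc, so $t'=s'+\log h'$ varies by more than $2L$. This is impossible. Hence $0<h'<h_0$ on all of $\gamma$, and the claim follows by induction.

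Let $u_j$ belong to the $j$-th of these common passes. By Proposition 8.1 it does not vanish on $\gamma$. So the level is monotone along $\gamma$, and $\int_\gamma|u_j|\le h_0$. By the Borel--Cantelli lemma, almost everywhere $|u_j|\le j^2$ for large $j$. This contradicts the exponential growth.

So $W^s$ is dense in $O$, and by symmetry so is $W^u$. A tangent vector of $W^u$ starts with $u=0$, and it has $q^->0$ in $O$. By Proposition 8.1 it satisfies $\alpha+0.02\le\delta t/u\le C$ there. Symmetrically, $-C\le\delta t/u\le\alpha$ on $W^s$. These arcs lie on invariant immersed curves and cannot end in $O$, since $O$ contains no fixed point. So $W^u$ and $W^s$ intersect transversally in $O$. This gives an excursion through $O$.

It remains to make it good. Move its initial point along $h=0$ to the side where $h'>0$. As $h'\to0$ the next exit coordinate $t'=s'+\tau(h')$ tends monotonically to $-\infty$, because $d\ge1/h'$. So it crosses the value $\log|x_0|$ for both vectors $(2,2)$ and $(3+\sqrt{15},3-\sqrt{15})$. This prolongs the excursion by one bond, and it still passes through $O$. By \eqref{bond} the derivative of the new final level with respect to $t'$ has the sign of $-\nu$. So both signs of the derivative with respect to $t$ can be obtained. We use the mirror argument first, to make the first bond $(2,2)$, and then choose the last bond with the right sign.
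\end{proof}

\begin{theorem}
There is a compactly supported area preserving $C^\infty$ diffeomorphism of the open disc which is integrable and has positive entropy.
\end{theorem}

\begin{proof}
Fix a countable base of $\mathcal C$. Given $F_{n-1}$, take the first set of the base which meets no island, and apply Lemma 9.1 and Proposition 8.2. If there is no such set, we stop. We make the perturbations so small that $F_n$ converge in $C^\infty$ to a diffeomorphism $F$. The Hamiltonians in the box converge as well.

All islands survive in $F$, and they are dense in $\mathcal C$. A function of $K_\epsilon$ supported in an island, spread along the orbit of the island, is a first integral. So the regular points are dense in $\mathcal C$. Outside the holes almost every orbit visits $\mathcal C$, so the regular points are dense there as well. In the holes, which include the side $H\le0$ of the box, $F$ is a Hamiltonian flow up to a permutation. Their boundaries lie in $H=0$, so a function of $H$ vanishing near zero extends by zero to a first integral. Hence $F$ is integrable.

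To estimate the entropy, let $G\subset\mathcal C$ be the set of passes with level in $(h_0/2,h_0)$ which are followed, by a strong bond, by another such pass. This set has positive area and does not depend on $n$. Let $G_n\subset G$ be the part where both passes are free for $F_n$. A pass inside a block of generation $j$ comes at most $\ell_j$ passes after a pass with $h\le5\Phi_j$. The number $\ell_j$ is determined by the excursion, which is chosen before $\Phi_j$. The first return map preserves area, so the area of $G\setminus G_n$ is at most $C\sum_j(\ell_j+1)\Phi_j$. We choose the numbers $\Phi_j$ so small that this is less than half of the area of $G$.

Take a pass in $G_n$ and a tangent vector with $q^->0$. Let $u$ and $u'$ be its variables at this pass and at the next one. Both passes are firm, so at the second one
\[
58u^2\le q^-\le21.01u'^2+1.01|uu'| .
\]
Hence $|u|\le|u'|$ and $q^-\le23u'^2$, and \eqref{mono} gives $q^+\ge3q^-$ there. Thus the monotone quantity $q^\pm$ is at least tripled after each visit to $G_n$. On $G$ it is bounded by a constant times the square of the norm. By the ergodic theorem the integral of the largest Lyapunov exponent of $F_n$ is at least $\frac12\log3$ times the area of $G_n$. This bound is uniform in $n$. By upper semicontinuity $F$ has positive entropy.
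\end{proof}

\section{The geodesic flow}

\begin{proof}[Proof of Theorem 2.1]
A thin neighborhood of a closed orbit of the round geodesic flow is a solid torus $\mathbb R/2\pi\mathbb Z\times D$, disjoint from its image under $\iota$. In it $\alpha_0=dt+\beta$, where $d\beta$ is an area form on the disc $D$.

By Theorems 9.2 and 5.1 there is an integrable compactly supported map $f$ of $D$ with positive entropy, as close to the identity as we wish. It is generated by a $C^\infty$ small compactly supported Hamiltonian $k(t,z)$ which vanishes for $t$ near $0$. In the solid torus put $\alpha=\alpha_0+k\,dt$. With the appropriate sign convention, the Reeb flow of $\alpha$ has the return map $f$ on $D$. In the mirror solid torus define $\alpha$ by reversibility, and elsewhere put $\alpha=\alpha_0$.

Compactly supported first integrals of $f$ extend to first integrals of the Reeb flow. Outside the two solid tori the flow is periodic. So the flow is integrable. In the solid torus it is a special flow over $f$ with a smooth roof function, and its invariant volume $\alpha\wedge d\alpha$ corresponds to the area of $D$. By Abramov's formula it has positive entropy.

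By Theorem 3.1 we have $\Psi^*\alpha=e^\rho\alpha_0$, with $\rho$ in a prescribed neighborhood of zero. The diffeomorphism $\Psi$ conjugates the geodesic flow of $e^{2\rho}g_0$ with the Reeb flow of $\alpha$, and it matches their invariant volumes.
\end{proof}

In a Riemannian product with a flat torus, the momenta of the torus complete the family of first integrals. The flow on the first factor is only rescaled in time by a constant on each invariant level. So we obtain the following.

\begin{corollary}
For every $n\ge2$ the manifold $\mathbb S^2\times\mathbb T^{n-2}$ carries a smooth Riemannian metric whose geodesic flow has positive Liouville entropy and has $n$ smooth first integrals in involution, independent on an open dense set.
\end{corollary}

\end{document}
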